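# Non-vanishing of a positive proportion of class group twists of a modular form

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a fixed holomorphic newform with trivial character. We prove that $L(s,f,\chi)$ has the least central order of vanishing allowed by its sign for a positive proportion of pairs $(K,\chi)$, where $K$ is imaginary quadratic and $\chi$ is a character of its class group. For almost all $K$ of discriminant prime to the level, this gives the bound $|D_K|^{1/2-\varepsilon}$ conjectured by Burungale and Tian. It also shows that, for most Heegner fields $K$, the rank of an elliptic curve over the Hilbert class field is at least a constant times the class number.

## 1. Introduction

Fix a holomorphic newform $f$ of even weight $k\ge2$, level $N$ and trivial character, with normalized Hecke eigenvalues $\lambda(n)$. Let $K$ be an imaginary quadratic field of discriminant $-D$ prime to $N$, with class number $h_K$ and quadratic character $\eta_K$. For a character $\chi$ of $\mathrm{Cl}(K)$, let $\theta_\chi(n)$ be the sum of $\chi$ over the ideals of norm $n$, and put
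$$L(s,f,\chi)=L^{(N)}(2s,\eta_K)\sum_n\lambda(n)\theta_\chi(n)n^{-s}.$$
The superscript $(N)$ removes the Euler factors at primes dividing $N$. The sign of the functional equation is $-\eta_K(N)=(-1)^\rho$, where $\rho\in\{0,1\}$. We study
$$\nu_f(K)=\frac1{h_K}\#\{\chi: L^{(\rho)}(\tfrac12,f,\chi)\ne0\}.$$

**Previous results.** Martin [Ma] gave exact formulas for averages of the central values over both $f$ and $\chi$, and noted that they are too crude to isolate one form. For a fixed $f$, the following was known about the $h_K=D^{1/2+o(1)}$ twists.

- Michel and Venkatesh [MV1] found $\gg D^{\delta}$ non-vanishing twists for any $\delta<1/2700$, in weight 2 with prime level inert in $K$. Liu, Masri and Young [LMY] allowed the level to vary.
- Templier [Te] obtained a small power of $D$ for derivatives, and hence for ranks over Hilbert class fields.
- Burungale and Tian [BT] proved, over totally real fields, that the number tends to infinity. They conjectured that it is $\gg D^{1/2-\varepsilon}$ [BT, Conjecture 1.1], and suggested a positive proportion as a further conjecture.

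The quantitative results divide a first moment by a subconvex bound. Even a bound of Weyl strength would give only $D^{1/6}$ in this way. Positive proportions are known for the degree two functions $L(s,\chi)$ [Bl, Ya], but those methods do not reach the degree four functions considered here.

**Theorem 1.** There is an absolute constant $C$ such that, for every $f$, uniformly in $X\ge1$ and $\delta\ge0$,
$$\#\{K: D\le X,\ (D,N)=1,\ \nu_f(K)\le\delta\}\le C\delta X+O_f(X^{2/3}).$$

**Corollary 2.** Consider fields with $(D,N)=1$ and $D\le X$.

(a) In any family of such fields of positive lower density, $L^{(\rho)}(\frac12,f,\chi)\neq0$ for $\gg X^{3/2}$ pairs $(K,\chi)$. This is a positive proportion of all pairs.

(b) Let $0<\varepsilon\le\frac12$. All but $O_{f,\varepsilon}(X^{1-\varepsilon/2})$ fields have at least $D^{1/2-\varepsilon}$ non-vanishing twists.

(c) Let $E/\mathbb Q$ be an elliptic curve of conductor $N$. For all but $C\delta X+O_E(X^{2/3})$ of the fields in which every prime dividing $N$ splits, the Heegner points generate a subgroup of rank greater than $\delta h_K$ in $E(H_K)$. Here $H_K$ is the Hilbert class field.

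Part (a) follows because $h_K/\sqrt D$ has bounded mean and a limiting distribution with no mass at $0$ [GS]. Part (b) follows from Siegel's theorem. In (c) the rank equals $\nu_f(K)h_K$, by the Gross–Zagier formula [GZ, CST].

We do not prove the conjecture for every individual $K$, and we do not compute $C$.

**Method.** We bound a mollified second moment over $K$ and $\chi$. Averages over both variables were used for other purposes in [FI, Di]. By orthogonality, the moment is a mean square over binary quadratic forms. Poisson summation handles Dirichlet polynomials of length less than $X$, but the mollified $L$-function is longer.

Beyond length $X$ we meet Kloosterman sums to square moduli. As in [DFI, KMV], Voronoi summation turns them into congruence conditions and produces a second main term. We avoid evaluating that term at the primes of the mollifier. Positivity, together with the holomorphy of $L(s,\mathrm{sym}^2f)$, forces it to be at most twice the diagonal term.

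**Conventions.** We write $e(x)=e^{2\pi ix}$, and $\tau$ is the divisor function. The letter $C$ denotes an absolute constant, not always the same one. Implied constants may depend on $f$ and on fixed parameters unless we say otherwise. We use Deligne's bound $|\lambda(n)|\le\tau(n)$.

## 2. Three facts about Fourier coefficients

Put $a(n)=\lambda(n)/\sqrt n$, with $a(x)=0$ for $x\notin\mathbb N$. A *translate* of $f$ is a form $F=f|\gamma$ with $\gamma\in GL_2^+(\mathbb Q)$, where scalars act trivially. Write
$$F(z)=\sum_{r\in\mathbb Q_{>0}}a_F(r)r^{k/2}e(rz).$$
The translate $f_\ell=f|\mathrm{diag}(\ell,1)$ has coefficients $a(n/\ell)$. For a smooth function $V$ of positive variables $x_i$, let
$$[V]_j=\max_{|\mathbf j|\le j}\ \sup_x\,|(x\partial_x)^{\mathbf j}V(x)|\prod_i(x_i+x_i^{-1}).$$

**(W) Wilton's bound.** Uniformly in the translate $F$, in $M>0$ and in $\vartheta\in\mathbb R$,
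$$\sum_r a_F(r)e(r\vartheta)V(r/M)\ll[V]_2.$$
For $V$ supported in $[1,4]$, apply Fourier inversion to $x^{-k/2}e^{2\pi x}V(x)$, and use that $y^{k/2}|F|$ is bounded independently of $\gamma$. A dyadic partition gives the general case. The same proof bounds a double sum, with two translates and a weight $V$ in two variables, by $O([V]_4)$.

**(V) Voronoi summation** (see [KMV, Appendix A]). Let $\mathcal J(x)=2\pi i^kxJ_{k-1}(4\pi x)$. If $\gamma=(\gamma_{ij})\in GL_2^+(\mathbb Q)$ has $\gamma_{21}>0$ and $V\in C_c^\infty(\mathbb R_+)$, then
$$\sum_ra_F(r)e\Big(\frac{r\gamma_{11}}{\gamma_{21}}\Big)V(r)=\sum_ra_{F|\gamma}(r)e\Big(-\frac{r\gamma_{22}}{\gamma_{21}}\Big)\int_0^\infty V(x)\mathcal J\Big(\frac{\sqrt{xr\det\gamma}}{\gamma_{21}}\Big)\frac{dx}x.$$

**(R) Rankin's theorem.** Let $\langle\,,\rangle$ be the volume-normalized Petersson product, scaled by a suitable constant depending on $k$. If the translates $F,F'$ are modular for $\Gamma(N_1)$ and $M\geq1$, then
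$$\sum_ra_F(r)\overline{a_{F'}(r)}V(r/M)=\langle F,F'\rangle\int_0^\infty V(x)\frac{dx}x+O\big(N_1^C[V]_CM^{-1/4}\big).$$
We recall why the dependence on $N_1$ is polynomial. Let $E_v(z,s)=\sum y^s|cz+d|^{-2s}$, summed over nonzero $(c,d)\equiv v\pmod{N_1}$. The function $\Gamma(s+k-1)^{-1}\int y^kF\overline{F'}E_v\,d\mu$ is $O(N_1^C)$ on $\Re s=2$, by unfolding. It is $O((N_1|s|)^C)$ on $\Re s=-1$, by the functional equation. Phragmén–Lindelöf applies between these lines, away from the pole at $s=1$. The Eisenstein series at $\infty$ is a constant multiple of $\sum_{(d,N_1)=1}\mu(d)d^{-2s}E_{(0,\bar d)}$, so we may shift the contour to $\Re s=3/4$.

## 3. A mean square over binary quadratic forms

Let $Q$ run over the $SL_2(\mathbb Z)$-classes of all positive definite integral binary quadratic forms, with discriminant $-D(Q)$. For a finitely supported sequence $c$, put
$$T_Q(c)=\sum_{v\in\mathbb Z^2_{\rm prim}/\pm1}c(Q(v)).$$

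Fix a large integer $A_0$ and a small $\kappa>0$, and put $Z=X^\kappa$. An *atom of length $M$* is a sequence
$$c(n)=a(n/\ell)V(n/M),\qquad \ell\in\mathbb N,\quad M\ge\tfrac14,\quad \ell M\le XZ,$$
where $V$ is real, smooth, supported in $[1,4]$, and $\|V\|_{C^{A_0}}\le1$. Let $\|c\|_{\rm at}$ be the infimum of $\sum|x_i|$ over finite representations $c=\sum x_ic_i$ by atoms.

**Theorem 3.** There are absolute constants $A_0$, $C$ and $\kappa\in(0,\frac1{20})$ such that
$$\sum_{X<D(Q)\le2X}|T_Q(c)|^2\le CX\|c\|_2^2+O_f\big(X^{1-10\kappa}\|c\|_{\rm at}^2\big).$$

In the proof, the exponents in $Z^C$ do not depend on $\kappa$, which is chosen last. Factors $X^\varepsilon$ are absorbed into $Z$. We may assume that all sequences are real.

### 3.1. Unfolding

Fix a smooth $w\ge0$, supported in $[\frac12,3]$ and equal to $1$ on $[1,2]$. Put $w_1=\frac12\int w$. Consider the positive semidefinite form
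$$\mathcal S(c_1,c_2)=\sum_Q\frac{w(D(Q)/X)}{|\mathrm{Aut}(Q)/\pm1|}T_Q(c_1)T_Q(c_2).$$
The sum in Theorem 3 is at most $3\mathcal S(c,c)$.

We expand $\mathcal S$ over pairs $(\pm v,\pm v')$ and unfold. The pairs with $v'=\pm v$ give
$$\mathcal S_{\rm diag}=\sum_mc_1(m)c_2(m)\sum_{b_0\bmod 2m}\ \sum_{c_0\in\mathbb Z}w\Big(\frac{4mc_0-b_0^2}X\Big).$$
Every other pair has trivial stabilizer in $PSL_2(\mathbb Z)$. It is equivalent to $v=(1,0)$, $v'=(\alpha,q)$ for a unique $q\ge1$ and $\alpha\in(\mathbb Z/q)^\times$.

For $Q=[m,b_0,c_0]$, put $n=Q(\alpha,q)$ and $b=2m\alpha+b_0q$. Then $4mn-b^2=q^2D(Q)$. The triples $(m,b,n)$ that occur are exactly those with
$$n\equiv\alpha^2m\pmod q,\qquad b\equiv\alpha m+\bar\alpha n\pmod{q^2},$$
where $\alpha\bar\alpha\equiv1\pmod{q^2}$. Poisson summation in $b$ gives $\mathcal S=\mathcal S_{\rm diag}+\sum_{q\ge1}\sum_{h\in\mathbb Z}\mathcal S_{h,q}$, where
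$$\mathcal S_{h,q}=\sum_{m,n}c_1(m)c_2(n)S_{h,q}(m,n)\,I_h\Big(\frac{\sqrt{mn}}X,\frac{q^2}X\Big),$$
$$S_{h,q}(m,n)=\sum_{\substack{\alpha\in(\mathbb Z/q)^\times\\ n\equiv\alpha^2m\ (q)}}e\Big(\frac{h(\alpha m+\bar\alpha n)}{q^2}\Big),\qquad I_h(\xi,t)=\frac1t\int w\Big(\frac{4\xi^2-b^2}t\Big)e\Big(-\frac{hb}t\Big)db.$$

Detecting the congruence with additive characters gives
$$S_{h,q}(m,n)=\frac1q\sum_{(\alpha,y)}e\Big(\frac{\gamma_{11}m+yn}{q^2}\Big),\qquad \gamma=\begin{pmatrix}\alpha(h-q\beta)&-\beta^2\\ q^2&y\end{pmatrix}.\tag{1}$$
The sum is over $\alpha\in(\mathbb Z/q)^\times$ and $y\bmod q^2$ such that $\beta=(\alpha y-h)/q$ is an integer. We have $\det\gamma=h^2$. Changing the representatives of $\alpha$ and $y$ multiplies $\gamma$ on each side by an integral upper unipotent matrix. Changing only that of $\alpha$ multiplies it only on the left.

Next, the integral has the form
$$I_h(\xi,t)=\frac2\xi\,\Re\Big[e\Big(-\frac{2h\xi}t\Big)B\Big(\frac h\xi,\frac t{\xi^2}\Big)\Big].\tag{2}$$
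Here $B(x,t)$ is smooth on $\mathbb R\times[0,\infty)$, vanishes for $t>8$, and decays rapidly in $x$ together with all its derivatives. To see this, rescale to $\xi=1$. Choose a smooth $\psi_0$ with $\psi_0(b)+\psi_0(-b)=1$ and $\psi_0(b)=0$ for $b\le-1$. Substituting $b=2-t\sigma$ gives (2) with
$$B(x,t)=\int\psi_0(2-t\sigma)\,w(4\sigma-t\sigma^2)\,e(x\sigma)\,d\sigma,$$
whose integrand is supported in $\frac18\le\sigma\le3$.

### 3.2. The diagonal and the zero frequency

**Lemma 4.** There is an absolute $\delta_1>0$ such that, for any two atoms,
$$\mathcal S_{\rm diag}+\sum_q\mathcal S_{0,q}=w_1X\sum_nc_1(n)c_2(n)+O(Z^CX^{1-\delta_1}).$$

*Proof.* Apply Poisson summation in $c_0$. The Gauss sum at frequency $j\neq0$ is $O(\sqrt{m(j,m)})$, so the inner double sum in $\mathcal S_{\rm diag}$ is $w_1X+O(\tau(m)\sqrt m)$. Atoms have $\|c_i\|_2\ll X^\varepsilon$, so this error is acceptable.

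For $h=0$, orthogonality of characters gives
$$S_{0,q}(m,n)=\sum_{g\mid(q,m,n)}\frac{\varphi(q)}{\varphi(q/g)}\sum_{\substack{\psi\bmod q/g\\ \psi^2=1}}\psi(m/g)\psi(n/g).$$
We use subconvexity for $GL_2$ [MV2]: for some absolute $\delta_1\in(0,\frac14]$ and all primitive $\psi$ modulo $d$,
$$L(\tfrac12+it,f\otimes\psi)\ll(1+|t|)d^{1/2-\delta_1}.$$
Write $g/\ell$ in lowest terms and bound the Euler factors at primes dividing $Nq$ trivially. On $\Re s=0$, the continued Dirichlet series then satisfies
$$\sum_ma(gm/\ell)\psi(m)m^{-s}\ll q^\varepsilon(1+|s|)\Big(\frac{(g,\ell)}g\Big)^{1/2}\Big(\frac qg\Big)^{1/2-\delta_1}.$$

Let the atoms have lengths $M_1,M_2$. By (2), only $q\le T$ contribute, where $T\ll(M_1M_2/X)^{1/2}$. Also by (2), the weight in $\mathcal S_{0,q}$ is $X(M_1M_2)^{-1/2}$ times a function of $(m/M_1,n/M_2)$ with bounded derivatives. Mellin inversion therefore gives
$$\sum_q\mathcal S_{0,q}\ll\frac{X^{1+\varepsilon}}{\sqrt{M_1M_2}}\sum_g(g,\ell_1\ell_2)\Big(\frac Tg\Big)^{2-2\delta_1}\ll X^{\delta_1+2\varepsilon}(M_1M_2)^{1/2-\delta_1}\ll Z^2X^{1-\delta_1}.\qquad\square$$

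### 3.3. The kernel of the second main term

Fix $\ell_1,\ell_2$. For $h\geq1$, put $N_1=N\ell_1\ell_2h^2$ and
$$\mathfrak c(h,q)=\frac1{2q^2}\sum_\pm\sum_{(\alpha,y)}\langle f_{\ell_1}|\gamma,f_{\ell_2}\rangle,$$
where the inner sum is the one in (1) for $\pm h$.

**Lemma 5.** There are numbers $\mathfrak c(h)\ll1$ such that
$$\sum_{q\le T}\mathfrak c(h,q)=\mathfrak c(h)T+O(N_1^3T^{1/2}).$$
Both bounds are uniform in $h,\ell_1,\ell_2$. For fixed $\ell_1,\ell_2$, the series $\sum_{h\geq1}\mathfrak c(h)h^{1-s}$ continues holomorphically to $\Re s>0$, with polynomial growth in closed vertical strips.

*Proof. Factorization.* Let $\pi$ be the automorphic representation of $f$, and let $\phi_i\in\pi$ be the adelic lift of $f_{\ell_i}$. The classical Petersson product is an integral over one component of the adelic quotient. Detecting that component by characters of the determinant gives
$$\langle f_{\ell_1}|\gamma,f_{\ell_2}\rangle=\sum_\psi\langle\pi(\gamma_{\rm fin})^{-1}\phi_1,\ \phi_2\cdot\psi\circ\det\rangle,$$
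summed over the $\psi$ with $\psi^2=1$ and $\pi\otimes\psi\cong\pi$.

A nontrivial $\psi$ occurs only if $f$ has complex multiplication, and it is then odd. Negating $(h,y,\beta)$ replaces $\gamma$ by $-\epsilon\gamma\epsilon$, where $\epsilon=\mathrm{diag}(-1,1)$. This fixes the term $\psi=1$ and negates the other term. So only $\psi=1$ contributes to $\mathfrak c(h,q)$.

That term is $\langle f,f\rangle\prod_p\omega_p(\gamma)$, where $\omega_p$ is a matrix coefficient of $\pi_p$. It satisfies $|\omega_p|\le1$ and is bi-invariant under the upper triangular matrices of $GL_2(\mathbb Z_p)$. Let $q_p$ be the $p$-part of $q$. The Chinese remainder theorem gives
$$\mathfrak c(h,q)=\langle f,f\rangle\prod_p\mathfrak c_p(h,q),\qquad \mathfrak c_p(h,q)=\frac{\varphi(q_p)}{q_p}\ \mathbb E_{\alpha\in\mathbb Z_p^\times,\ \beta\in\mathbb Z_p}\ \omega_p(\gamma),$$
where $y=(h+q\beta)/\alpha$. For a unit $u$, the substitutions $(h,\beta)\mapsto(uh,u\beta)$ and $(q,\beta)\mapsto(uq,\beta/u)$ multiply $\gamma$ by diagonal unit matrices. Hence $\mathfrak c_p(h,q)$ depends only on $v_p(h)$ and $v_p(q)$.

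*The mean over $q$.* We always have $|\mathfrak c_p|\le1$, and $\mathfrak c_p(h,q)=\varphi(q_p)/q_p$ if $p\nmid N_1$. Thus $\mathfrak c(h,\cdot)=1*b$ with $\sum|b(n)|n^{-1/2}\ll N_1^3$. This proves the first assertion, with
$$\mathfrak c(h)=\langle f,f\rangle\prod_p\mathfrak c_p(h),\qquad \mathfrak c_p(h)=\int_{\mathbb Z_p}\mathfrak c_p(h,q)\,dq.$$

*The series over $h$.* Put $j=v_p(h)$ and $i=\min(v_p(q),v_p(\beta))$. The entries of $\gamma$ generate the ideal $(h,q^2,\beta^2)$ of $\mathbb Z_p$. So the elementary divisors of $\gamma$ have ratio $p^{2l}$, where $l=\max(j-2i,0)$. The pairs $(q,\beta)$ with a given $i$, weighted by $\varphi(q_p)/q_p$, have measure $p^{-2i}(1+O(1/p))$.

Since $\pi_p$ is tempered, $\omega_p(\gamma)\ll_{\ell_1,\ell_2}(l+1)p^{-l}$ [CHH]. Hence $p^j\mathfrak c_p(p^j)\ll_{\ell_1,\ell_2}(j+1)^2$, and each Euler factor of our series converges absolutely for $\Re s>0$.

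If $p\nmid N\ell_1\ell_2$, then $\omega_p$ is the spherical function. It equals $1$ for $l=0$, and for $l\ge1$ it equals
$$p^{-l}\,\frac{\lambda(p^{2l})-\lambda(p^{2l-2})/p}{1+1/p}.$$
Therefore $\mathfrak c_p(1)=1-p^{-2}$ and
$$p^j\mathfrak c_p(p^j)=\sum_{0\le i\le j/2}\lambda(p^{2j-4i})+O\big((j+1)^2/p\big).$$
The sum on the right is the $p^j$-th coefficient of $L(s,\mathrm{sym}^2f)$. Our series is thus $L(s,\mathrm{sym}^2f)$ times an Euler product that converges absolutely for $\Re s>0$. The symmetric square $L$-function is entire, with polynomial growth in strips [Sh, GJ]. $\square$

Define
$$G_{\ell_1,\ell_2}(\xi)=\sum_{h\ge1}\mathfrak c(h)\int_0^\infty I_h(\xi,t)\,\mathcal J(h\xi/t)\,dt.$$

**Lemma 6.** For fixed $\ell_1,\ell_2$, we have $G_{\ell_1,\ell_2}(\xi)\to0$ as $\xi\to0$. For $\xi\geq1$ and every $\varepsilon>0$, we have $G_{\ell_1,\ell_2}(\xi)\ll_{\ell_1,\ell_2,\varepsilon}\xi^\varepsilon$.

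*Proof.* Rescaling gives $G_{\ell_1,\ell_2}(\xi)=\sum_hh\,\mathfrak c(h)W(h/\xi)$, where
$$W(x)=2\pi i^k\int_0^\infty I_x(1,t)J_{k-1}(4\pi x/t)\frac{dt}t.$$
Since $\int_0^\infty|J_{k-1}(y)|\,dy/y<\infty$, formula (2) shows that $W$ is bounded and decays rapidly at infinity. This gives the first claim.

Substituting $t\mapsto xt$ shows that $xW'(x)$ is the same integral with $w(u)$ replaced by $-(uw(u))'$. So every $(x\partial_x)^jW$ is bounded and rapidly decaying. The Mellin transform of $W$ is therefore holomorphic in $\Re s>0$ and decays rapidly on vertical lines. Apply Mellin inversion and use Lemma 5 to shift to $\Re s=\varepsilon$. $\square$

### 3.4. The asymptotic formula

Call an atom *long* if $M\ge X/(4Z)$. It then has $\ell\le4Z^2$, and we rewrite it as $a(n/\ell)V(n/X)$ with $V$ supported in $[1/(4Z),4Z]$. Fix a smooth $U:[0,\infty)\to[0,1]$ that is $0$ on $[0,1]$ and $1$ on $[2,\infty)$.

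**Proposition 7.** There is an absolute $\delta_2>0$ such that, for long atoms $c_i(n)=a(n/\ell_i)V_i(n/X)$,
$$\frac{\mathcal S(c_1,c_2)}X=w_1\langle f_{\ell_1},f_{\ell_2}\rangle\int V_1V_2\frac{dx}x+\iint V_1(x_1)V_2(x_2)G_{\ell_1,\ell_2}(\sqrt{x_1x_2})\frac{dx_1dx_2}{x_1x_2}+O(Z^CX^{-\delta_2}).$$

*Proof.* Lemma 4 and (R) give the first term. By (2), the frequencies $|h|>Z^3$ are negligible on both sides. So let $0<|h|\le Z^3$. Put $t=q^2/X$, and let $H\geq2$ be a parameter.

*Step 1: small $q$.* Suppose $t\le2H^{-2}$. Cut off $I_h(\sqrt{x_1x_2},t)$ smoothly near the support of $V_1(x_1)V_2(x_2)$. We claim that its Fourier transform in $(x_1,x_2)$ has $L^1$ norm $O(Z^Ct^{-1/2})$.

As in [SSS], split the function smoothly into $O(Z^Ct^{-1/2})$ pieces, on each of which $x_2/x_1=\varsigma^2+O(\sqrt t)$ for some $\varsigma\in[Z^{-C},Z^C]$. On one piece, write $x_2=\varsigma^2x_1+\sqrt t\,x'$. Then
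$$2\sqrt{x_1x_2}=\varsigma x_1+\frac{x_2}\varsigma-\frac{t\,x'^2}{\varsigma(\sqrt{x_2}+\varsigma\sqrt{x_1})^2}.$$
So each of the two conjugate terms in (2) is a linear phase times a function of $(x_1,x')$ whose support and first four derivatives are $O(Z^C)$. Linear phases and linear changes of variable preserve the $L^1$ norm of the Fourier transform. The claim follows.

Now (1) and (W) give $\mathcal S_{h,q}\ll qZ^Ct^{-1/2}=Z^CX^{1/2}$. We may therefore insert the factor $U(H^2t)$ in $\mathcal S_{h,q}$, at total cost $O(Z^CX/H)$. Since $\mathcal J(x)\ll x^{1/2}$, we may insert it in the integral defining $G_{\ell_1,\ell_2}$ at the same cost.

*Step 2: Voronoi summation.* Write $P_1\preceq P_2$ for $P_1\ll(ZH)^CP_2$. Put
$$\Psi(x_0,x_2,t)=V_2(x_2)U(H^2t)\int V_1(x_1)I_h(\sqrt{x_1x_2},t)\,\mathcal J\Big(\frac{|h|\sqrt{x_0x_1}}t\Big)\frac{dx_1}{x_1}.$$
We have $[\Psi]_j\preceq1$ for any fixed $j$, once $A_0$ is large enough. Indeed, integration by parts moves $x_0\partial_{x_0}$ onto the variable $x_1$ and gives decay for large $x_0$. For small $x_0$ we use $\mathcal J(x)\ll x^k$.

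Apply (V) to the sum over $m$, with the matrix $\gamma$ of (1). The contribution of $h$ becomes
$$\sum_q\frac1{qN_1}\sum_{0\le y<N_1q^2}\ \sum_{n,r}a(n/\ell_2)\,a_{F_{q,y}}(r)\,e\Big(\frac{(n-r)y}{q^2}\Big)\Psi\Big(\frac rX,\frac nX,\frac{q^2}X\Big).\tag{3}$$
Here $F_{q,y}=\sum_\alpha f_{\ell_1}|\gamma$, and we have repeated the sum over $y$ exactly $N_1$ times.

If $\gamma'\equiv\gamma\pmod{N_1}$ and both have determinant $h^2$, then $\gamma'\gamma^{-1}\in\Gamma(N\ell_1)$. Hence $f_{\ell_1}|\gamma$ depends only on $\gamma\bmod N_1$ and is modular for $\Gamma(N_1)$. In particular $j=N_1(n-r)$ is an integer.

*Step 3: the terms $r=n$.* By (R), these terms for $h$ and $-h$ together give
$$2\sum_qq\,\mathfrak c(|h|,q)\int\Psi(x,x,q^2/X)\frac{dx}x,$$
with error $\preceq X^{3/4}$. By Lemma 5 and partial summation, this is
$$X\,\mathfrak c(|h|)\iint\Psi(x,x,t)\,\frac{dx}x\,dt,$$
with another error $\preceq X^{3/4}$. This is the required term of $G_{\ell_1,\ell_2}$.

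*Step 4: the terms $r\neq n$.* The sum $F_{q,y}$ is empty unless $d=(q,y)$ divides $h$. We claim that, for given $q$ and $d$, it depends only on $y/d$ modulo $N_1$.

The solutions of $\alpha y-q\beta=h$ form a line $(\alpha_0+iq/d,\ \beta_0+iy/d)$ with $i\in\mathbb Z$, and $F_{q,y}$ is a sum over $i\bmod d$. On this line, $(\alpha,q)=1$ is equivalent to $(\alpha,q,h)=1$. So the summand also has period $N_1$ in $i$. As $i$ runs modulo $N_1$, the pair $(\alpha,\beta)$ runs over all solutions of
$$\alpha(y/d)-(q/d)\beta\equiv h/d\pmod{N_1}.$$
This proves the claim.

Now fix $d$ and the class of $y/d$, and detect $(y/d,q/d)=1$ by Möbius inversion. Then $y$ runs over a progression whose modulus is a multiple of $g$ and a divisor of $gN_1$, for some $g\mid q$. The sum of $e(jy/(N_1q^2))$ over this progression is at most $N_1q^2/g$ in size, and it vanishes unless $q^2/g$ divides $j$. At most $N_1^4$ different forms $F=f_{\ell_1}|\gamma$ occur. So the terms $r\neq n$ of (3) are
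$$\preceq X^{1/2}\max_F\sum_{j\ne0}\mathfrak w(j)\sup_t|\mathcal C_F(j,t)|,$$
where
$$\mathcal C_F(j,t)=\sum_{N_1(n-r)=j}a(n/\ell_2)a_F(r)\Psi\Big(\frac rX,\frac nX,t\Big),\qquad \mathfrak w(j)=\sum_{q\ge\sqrt X/H}\ \sum_{\substack{g\mid q\\ (q^2/g)\mid j}}\frac1g.$$

Split $r$ smoothly into ranges $r\asymp2^iX$ with $i\in\mathbb Z$. In one range we have $|j|\le J$, where $J\preceq2^{|i|}X$. Parseval's identity and the two-variable form of (W) give $\sum_j|\partial_t\mathcal C_F(j,t)|^2\preceq4^{-|i|}$. Since $\Psi$ has compact support in $t$, it follows that
$$\sum_j\sup_t|\mathcal C_F(j,t)|^2\preceq4^{-|i|}.$$
Also $\mathfrak w(j)\le\tau(|j|)^2$, and
$$\sum_{0<|j|\le J}\mathfrak w(j)\le2J\sum_{q\ge\sqrt X/H}\frac{\tau(q)}{q^2}\preceq JX^{-1/2}.$$
By Cauchy–Schwarz, this range contributes $\preceq2^{-|i|/3}X^{3/4}$.

The nonzero frequencies thus have total error $\ll Z^C(X/H+H^CX^{3/4})$. Take $H$ to be a small absolute power of $X$. $\square$

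### 3.5. Positivity and the proof of Theorem 3

Write $c=c^\flat+c^\sharp$, where $c^\sharp(n)=c(n)U(nZ/X)$. Then $\mathcal S(c,c)\le2\mathcal S(c^\flat,c^\flat)+2\mathcal S(c^\sharp,c^\sharp)$. Both parts have $\ell^2$ norm at most $\|c\|_2$. Both are combinations of atoms with coefficient sum $O(\|c\|_{\rm at})$.

The atoms of $c^\flat$ have length at most $2X/Z$, so their nonzero frequencies are negligible by (2). Lemma 4 gives the required bound for $c^\flat$ when $\kappa$ is small.

The atoms of $c^\sharp$ are long. Write $c^\sharp(n)=\sum_ia(n/\ell_i)V_i(n/X)$, absorbing the coefficients into the $V_i$, and define
$$\mathcal D(u)=w_1\sum_{i,j}\langle f_{\ell_i},f_{\ell_j}\rangle\int V_i(e^{-u}x)V_j(x)\frac{dx}x,$$
$$\mathcal G(u)=\sum_{i,j}\iint V_i(x_1)V_j(x_2)\,G_{\ell_i,\ell_j}\big(e^{u/2}\sqrt{x_1x_2}\big)\frac{dx_1dx_2}{x_1x_2}.$$
For small $\kappa$, Proposition 7 and (R) give
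$$X^{-1}\mathcal S(c^\sharp,c^\sharp)=\mathcal D(0)+\mathcal G(0)+O(X^{-10\kappa}\|c\|_{\rm at}^2),\qquad \mathcal D(0)=w_1\|c^\sharp\|_2^2+O(X^{-10\kappa}\|c\|_{\rm at}^2).$$
It therefore suffices to prove the exact inequality
$$\mathcal G(0)\le2\mathcal D(0).\tag{4}$$

Freeze the data $(\ell_i,V_i)$. The function $\mathcal D$ has compact support. By Lemma 6, $\mathcal G(u)\to0$ as $u\to-\infty$, and $\mathcal G(u)\ll e^{\varepsilon u}$ for $u\geq0$ and every $\varepsilon>0$. The constants here may depend on the frozen data in any way.

For a new parameter $X'$, put $c_u(n)=\sum_ia(n/\ell_i)V_i(n/(e^uX'))$, and form $\mathcal S$ with $X'$ in place of $X$. By Proposition 7,
$$\lim_{X'\to\infty}\mathcal S(c_u,c_v)/X'=\mathcal D(u-v)+\mathcal G(u+v).$$
Also $\mathcal D(0)\geq0$, by (R). Since $\mathcal S$ is positive semidefinite,
$$\big(\mathcal D(u-v)+\mathcal G(u+v)\big)^2\le\big(\mathcal D(0)+\mathcal G(2u)\big)\big(\mathcal D(0)+\mathcal G(2v)\big),\tag{5}$$
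and both factors on the right are nonnegative.

Take any $\mathcal D_1>\mathcal D(0)$. Choose $T>0$ so large that $\mathcal D$ vanishes on $[2T,\infty)$ and $\mathcal D(0)+\mathcal G(-2T)\le\mathcal D_1$. Put $u_j=2T(2^j-1)$ and $y_j=\mathcal G(u_j)/\mathcal D_1$. Then (5), with $u=u_j+T$ and $v=-T$, gives
$$y_j^2\le1+y_{j+1}.$$
If $y_0>2$, induction gives $y_j\ge2(y_0/2)^{2^j}$. This is exponential growth in $u_j$, which contradicts $\mathcal G(u)\ll e^{\varepsilon u}$. Hence $\mathcal G(0)\le2\mathcal D_1$. This proves (4) and Theorem 3. $\square$

## 4. Proof of Theorem 1

By dyadic decomposition we may assume $X<D\le2X$, with $X$ large in terms of $f$. Put $\mathcal L=\log X$, and write $\mathbb E_\chi$ for the average over the characters of $\mathrm{Cl}(K)$.

Let $\theta^*_\chi(n)$ be the sum of $\chi$ over the primitive ideals of norm $n$. Such ideals in the class of $Q$ correspond to the pairs $\pm v$ of primitive vectors with $Q(v)=n$. If $Q_0$ is the principal form, we get
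$$\mathbb E_\chi\Big|\sum_nc(n)\theta_\chi^*(n)\Big|^2=\sum_{D(Q)=D}|T_Q(c)|^2,\qquad \mathbb E_\chi\sum_nc(n)\theta^*_\chi(n)=T_{Q_0}(c).\tag{6}$$
Dropping $\chi$ from the notation and writing $\eta=\eta_K$, we also have
$$\theta(m)\theta(n)=\sum_{g\mid(m,n)}\eta(g)\theta(mn/g^2),\qquad\theta(n)=\sum_{d^2\mid n}\theta^*(n/d^2).\tag{7}$$
We use (7) as formal rules for any completely multiplicative $\eta$ with values in $\{0,\pm1\}$.

### 4.1. The mollifier

Let $A_p(s)=\sum_{j\geq0}a(p^j)\theta(p^j)p^{-js}$. Write $x=p^{-1/2}$, and abbreviate $\lambda(p),\theta(p),\eta(p)$ to $\lambda,\theta,\eta$. For $p\nmid N$, the local Rankin–Selberg identity gives
$$A_p(0)^{-1}=\frac{1-\lambda\theta x+(\theta^2+\eta\lambda^2-2\eta)x^2-\eta\lambda\theta x^3+\eta^2x^4}{1-\eta x^2}.$$
For $p\mid N$ we have $A_p(0)^{-1}=1-\lambda\theta x+\eta\lambda^2x^2$.

Fix $P\in C_c^\infty((-1,1))$ with $P(0)=1$. Let $R=X^\Delta$, where $0<\Delta\le\kappa/100$ will be an absolute constant. Define
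$$\mathcal M=\sum_d\mu(d)P\Big(\frac{\log d}{\log R}\Big)\prod_{p\mid d}\big(1-A_p(0)^{-1}\big)=\sum_{m\le R^2}x_\eta(m)\theta(m).$$
Then $\sum_m|x_\eta(m)|\ll R$.

For $\Phi\in C_c^\infty((-1,1+\kappa/2))$, define $Y_\Phi$, and then the sequence $c_\eta$ using (7), by
$$Y_\Phi=\sum_na(n)\theta(n)\Phi\Big(\frac{\log n}{\mathcal L}\Big),\qquad Y_\Phi\mathcal M=\sum_nc_\eta(n)\theta^*(n).$$
We treat these cutoffs, which are smooth on a logarithmic scale, by Fourier inversion as in [GT, Appendix D].

**Lemma 8.** Write $\|\Phi\|=\|\Phi\|_{C^{A_1}}$ for a large absolute $A_1$. If $X$ is large in terms of $f$ and $\Delta$, then, uniformly in $\Phi$:

1. $\sum_K\mathbb E_\chi|Y_\Phi\mathcal M|^2\le C_\Delta\|\Phi\|^2X$, with $C_\Delta$ independent of $f$.
2. $\sum_K|\mathbb E_\chi Y_\Phi\mathcal M-c_{\eta_K}(1)|^2\ll\|\Phi\|^2X^{2/3}$.
3. $|c_\eta(1)-\Phi(0)|\le C\Delta\|\Phi\|$ for every $\eta$.

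*Proof. Decomposition into atoms.* By (7),
$$c_\eta(n)=\sum_mx_\eta(m)\sum_{g\mid m}\eta(g)\sum_{\substack{d\ge1\\ m\mid gd^2n}}a(n')\,\Phi\Big(\frac{\log n'}{\mathcal L}\Big),\qquad n'=\frac{g^2d^2n}m.$$
Write $gd^2/m=u_0/v$ in lowest terms, and put $u=gu_0$. Then $v\le R^2$ and $u\ge d^2/R^2$. The divisibility condition is $v\mid n$, and $n'=un/v$. The Hecke relations give
$$\mathbf 1_{v\mid n}\,a(un/v)=\sum_{l\mid u,\ (l,N)=1}\frac{\mu(l)}l\,a(u/l)\,a\Big(\frac n{vl}\Big).$$
On the support, $vl\cdot n\le v^2n'\le XZ$. A smooth dyadic partition in $n$ therefore produces atoms. Since $\sum_d\tau(u)^2u^{-1/2}\ll RX^\varepsilon$ over the $d$ that occur, we obtain
$$\|c_\eta\|_{\rm at}\ll R^3\|\Phi\|.\tag{8}$$

*Local factors.* Write $\Phi(u)=\int_{(1)}\tilde\Phi(\zeta)e^{-\zeta u}\frac{d\zeta}{2\pi i}$, and similarly for $P$ with variable $\zeta'$. Put $s=\zeta/\mathcal L$ and $z=\zeta'/\log R$. Then
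$$c_\eta(n)=\iint\tilde\Phi(\zeta)\tilde P(\zeta')\prod_pF_p[v_p(n)]\,\frac{d\zeta\,d\zeta'}{(2\pi i)^2},\tag{9}$$
where $F_p[j]$ is the coefficient of $\theta^*(p^j)$ in
$$F_p=A_p(s)\big(1-p^{-z}(1-A_p(0)^{-1})\big)=1+(1-p^{-z})(A_p(s)-1)+p^{-z}\big(A_p(s)-A_p(0)\big)A_p(0)^{-1}.$$
For each $n$ the sums converge absolutely, since $\Re s,\Re z>0$.

Set $\delta_p=|1-p^{-z}|p^{-1/\mathcal L}$ and $\delta'_p=|1-p^{-s}|p^{-1/\log R}$. The norm $\|\sum b_j\theta(p^j)\|=\sum(j+1)|b_j|$ is submultiplicative, and it dominates the $\ell^1$ norm in the basis $\theta^*(p^j)$. In this norm $A_p(0)^{-1}=1+O(p^{-1/2})$. Consequently,
$$F_p=1+a(p)(p^{-s}-p^{-z})\theta^*(p)+O\Big(\frac{\delta_p+\delta_p'}p\Big),\tag{10}$$
$$F_p[0]=1+(1-p^{-z})\frac{\lambda(p^2)}{p^{1+2s}}+O\Big(\frac{\delta_p}{p^2}+\frac{\delta'_p}p\Big).\tag{11}$$
We have $|p^{-s}-p^{-z}|\le\delta_p+\delta_p'\le4$. Mertens' estimates give
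$$\sum_p\frac{\delta_p}p\ll\log(1+|\zeta'|/\Delta),\qquad\sum_p\frac{\delta_p'}p\ll\log(1+\Delta|\zeta|).\tag{12}$$
The constants in (10)–(12) are absolute.

*Removing the dependence on $K$.* View $F_p$ as a sequence of coefficients, and write
$$F_p=F_p^0+\mathbf 1_{\eta(p)=1}F_p^++\mathbf 1_{\eta(p)=-1}F_p^-,$$
where $F_p^0$ is its value when $\eta(p)=0$. The main terms in (10) do not involve $\eta$. Hence
$$\|F_p^0\|_2+\|F_p^+\|_2+\|F_p^-\|_2\le1+C(\delta_p+\delta_p')/p.$$
Expanding (9) gives $c_\eta=\sum_{\mathbf d}\iota_{\mathbf d}(\eta)c_{\mathbf d}$. Here $\mathbf d=(d_+,d_-)$ runs over coprime squarefree pairs, $\iota_{\mathbf d}(\eta)\in\{0,1\}$, and $c_{\mathbf d}$ does not depend on $\eta$.

Each $c_{\mathbf d}$ is an alternating sum of $\tau(d_+d_-)$ sequences $c_{\eta'}$. It vanishes if $d_+d_->R$, because the contribution of the $d$-th term of $\mathcal M$ depends only on the values $\eta(p)$ with $p\mid d$. By Minkowski's inequality, (12) and (8),
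$$\sum_{\mathbf d}\|c_{\mathbf d}\|_2\le C_\Delta\|\Phi\|,\qquad\sum_{\mathbf d}\|c_{\mathbf d}\|_{\rm at}\ll R^5\|\Phi\|.\tag{13}$$
Part 1 now follows from (6), the triangle inequality over $\mathbf d$, and Theorem 3.

*Part 2.* Write $Q_0=x^2+\epsilon xy+c_0y^2$, with $\epsilon\in\{0,1\}$ and $D=4c_0-\epsilon$. For an atom $c$,
$$T_{Q_0}(c)-c(1)=\sum_{1\le y\ll Z^{1/2}}\ \sum_{\substack{|x|\ll(XZ)^{1/2}\\(x,y)=1}}c(x^2+\epsilon xy+c_0y^2).$$
Fix $\epsilon$ and $y$. The polynomial $x^2+\epsilon xy$ takes each value at most twice. So Parseval's identity and (W) give
$$\sum_{j\in\mathbb Z}\Big|\sum_xc(x^2+\epsilon xy+j)\Big|^2\ll(XZ)^{1/2},$$
with $x$ in the same range as above. Thus $\sum_K|T_{Q_0}(c)-c(1)|^2\ll Z^2X^{1/2}$. Combining this with (6) and (13) proves part 2.

*Part 3.* Fix $\Delta,\zeta,\zeta'$ and let $X\to\infty$. Uniformly in $\eta$, we have $\max_p|F_p[0]-1|\to0$, while $\sum_p|F_p[0]-1|$ stays bounded. By (11) and (12),
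$$\sum_p\log F_p[0]=\sum_p\lambda(p^2)\big(p^{-1-2s}-p^{-1-2s-z}\big)+O\big(\log(1+\Delta|\zeta|)\big)+o(1),$$
with an absolute constant in the $O$-term. The sum on the right tends to $0$, because the symmetric square $L$-function is holomorphic and nonzero at $1$. Hence
$$\limsup_{X\to\infty}\ \sup_\eta\Big|\prod_pF_p[0]-1\Big|\le C\Delta|\zeta|^C.$$
By (12) the product is always at most $(2|\zeta\zeta'|/\Delta)^C$, and $|\tilde\Phi(\zeta)|\le C\|\Phi\||\zeta|^{-A_1}$. Dominated convergence in (9) proves part 3. $\square$

### 4.2. The approximate functional equation

Call $K$ *good* if $L(s,\eta_K)$ has no zero with $\Re s>0.9$ and $|\Im s|\le1$. The large sieve zero-density estimate [Mo, Theorem 12.2] bounds the number of such zeros, over all primitive characters of conductor at most $2X$, by $O(X^{0.6+\varepsilon})$. So all but $O(X^{2/3})$ fields are good.

For good $K$, apply the Borel–Carathéodory and three circles theorems to $\log L(s,\eta_K)$ on discs centered at $3/2$. They give $(L'/L)(s,\eta_K)\ll\mathcal L^{1/2}$ for $|s-1|\le1/200$. In particular,
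$$L(1,\eta_K)\asymp L(1+1/\mathcal L,\eta_K)\gg1/\mathcal L.$$
With $s=\zeta/\mathcal L$, put
$$\Xi_K(\zeta)=\Big(\frac{ND}{4\pi^2X}\Big)^s\frac{\Gamma(k/2+s)^2}{\Gamma(k/2)^2}\,\frac{L^{(N)}(1+2s,\eta_K)}{L^{(N)}(1,\eta_K)}.$$
On $\Re\zeta=1$, this is $1+O(|\zeta|\mathcal L^{-1/2})$ when $|\zeta|\le\mathcal L^{1/2}$, and it is always $O(\mathcal L^2)$. Therefore
$$\Xi_K(\zeta)=1+O(|\zeta|^5\mathcal L^{-1/2}).\tag{14}$$
In particular $|\Xi_K(\zeta)|\le2|\zeta|^5$ for large $X$.

Fix an even smooth probability density $\phi$ supported in $[-\kappa/8,\kappa/8]$, and let $\hat\phi(\zeta)=\int\phi(u)e^{\zeta u}du$. The function
$$\Lambda(s)=(ND/4\pi^2)^s\,\Gamma(k/2+s)^2L(\tfrac12+s,f,\chi)$$
is entire and satisfies $\Lambda(-s)=(-1)^\rho\Lambda(s)$. Integrating $\Lambda(s)\hat\phi(s\mathcal L)s^{-\rho-1}$ along $\Re s=\pm2$ gives
$$\mathcal Y(\chi):=\frac{L^{(\rho)}(\frac12,f,\chi)}{2\mathcal L^\rho L^{(N)}(1,\eta_K)}=\sum_na(n)\theta_\chi(n)\Phi_K\Big(\frac{\log n}{\mathcal L}\Big),$$
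where
$$\Phi_K(u)=\int_{(1)}\Xi_K(\zeta)\hat\phi(\zeta)e^{\zeta(1-u)}\frac{d\zeta}{2\pi i\,\zeta^{\rho+1}}.\tag{15}$$

Shifting the contour far to the right shows that the terms with $n>X^{1+\kappa/4}$ are negligible. Fix $\Phi_0\in C_c^\infty((-1,1+\kappa/2))$ equal to $1$ on $[0,1+\kappa/4]$. For good $K$ we then have
$$\mathcal Y=Y_{\Phi_0\Phi_K}+O(X^{-2}).$$
By (14) and (15), $\|\Phi_0\Phi_K\|\le C$ and
$$\Phi_K(0)=\int\phi(u)(1+u)^\rho\,du+o(1)=1+o(1).$$

### 4.3. Conclusion

Choose the absolute constant $\Delta$ so small that Lemma 8(3), applied to $\Phi=\Phi_0\Phi_K$, gives $|c_{\eta_K}(1)-1|\le\frac14$ for all good $K$ and large $X$.

By (15), $\Phi_0\Phi_K$ is an integral of the functions $\Phi_0(u)e^{-\zeta u}$, which do not depend on $K$. The coefficients are bounded by $C|\zeta|^5|\hat\phi(\zeta)|$, which decays rapidly. Minkowski's inequality and Lemma 8(1) therefore give
$$\sum_{K\text{ good}}\mathbb E_\chi|\mathcal Y\mathcal M|^2\le CX.$$
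In the same way, Lemma 8(2) and Chebyshev's inequality show that $|\mathbb E_\chi\mathcal Y\mathcal M|\ge\frac12$ for all but $O(X^{2/3})$ good fields.

For each remaining field, Cauchy–Schwarz gives
$$\tfrac14\le\nu_f(K)\,\mathbb E_\chi|\mathcal Y\mathcal M|^2.$$
Summing over those with $\nu_f(K)\le\delta$ shows that there are at most $4C\delta X$ of them. This proves Theorem 1. $\blacksquare$

## References

[Bl] V. Blomer, *Non-vanishing of class group L-functions at the central point*, Ann. Inst. Fourier 54 (2004).

[BT] A. Burungale, Y. Tian, *Horizontal non-vanishing of Heegner points and toric periods*, arXiv:1712.01465.

[CHH] M. Cowling, U. Haagerup, R. Howe, *Almost L² matrix coefficients*, J. Reine Angew. Math. 387 (1988).

[CST] L. Cai, J. Shu, Y. Tian, *Explicit Gross–Zagier and Waldspurger formulae*, Algebra Number Theory 8 (2014).

[DFI] W. Duke, J. Friedlander, H. Iwaniec, *Bounds for automorphic L-functions II*, Invent. Math. 115 (1994).

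[Di] J. Ditchen, *On the average distribution of primes represented by binary quadratic forms*, arXiv:1312.1502.

[FI] É. Fouvry, H. Iwaniec, *Low-lying zeros of dihedral L-functions*, Duke Math. J. 116 (2003).

[GJ] S. Gelbart, H. Jacquet, *A relation between automorphic representations of GL(2) and GL(3)*, Ann. Sci. ENS 11 (1978).

[GS] A. Granville, K. Soundararajan, *The distribution of values of $L(1,\chi_d)$*, Geom. Funct. Anal. 13 (2003).

[GT] B. Green, T. Tao, *Linear equations in primes*, Ann. of Math. 171 (2010).

[GZ] B. Gross, D. Zagier, *Heegner points and derivatives of L-series*, Invent. Math. 84 (1986).

[KMV] E. Kowalski, P. Michel, J. VanderKam, *Rankin–Selberg L-functions in the level aspect*, Duke Math. J. 114 (2002).

[LMY] S.-C. Liu, R. Masri, M. Young, *Rankin–Selberg L-functions and the reduction of CM elliptic curves*, Res. Math. Sci. 2 (2015).

[Ma] K. Martin, *Exact double averages of twisted L-values*, arXiv preprint (2020).

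[Mo] H. Montgomery, *Topics in Multiplicative Number Theory*, Lecture Notes in Math. 227 (1971).

[MV1] P. Michel, A. Venkatesh, *Heegner points and non-vanishing of Rankin/Selberg L-functions*, Clay Math. Proc. 7 (2007).

[MV2] P. Michel, A. Venkatesh, *The subconvexity problem for GL₂*, Publ. Math. IHÉS 111 (2010).

[Sh] G. Shimura, *On the holomorphy of certain Dirichlet series*, Proc. London Math. Soc. 31 (1975).

[SSS] A. Seeger, C. Sogge, E. Stein, *Regularity properties of Fourier integral operators*, Ann. of Math. 134 (1991).

[Te] N. Templier, *Minoration du rang des courbes elliptiques sur les corps de classes de Hilbert*, arXiv:0811.2260.

[Ya] L. Yang, *A non-split Motohashi formula for toric periods over number fields*, arXiv:2610.22728.
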